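\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\frko}{{\mathfrak o}}
\newcommand{\bo}{\breve{\mathfrak o}}
\newcommand{\vpi}{\varpi}
\newcommand{\Lam}{\Lambda}
\newcommand{\Ome}{\Omega}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\XX}{{\mathbb X}}
\newcommand{\cale}{{\mathcal E}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\calh}{{\mathcal H}}
\newcommand{\call}{{\mathcal L}}
\newcommand{\calm}{{\mathcal M}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\calq}{{\mathcal Q}}
\newcommand{\cals}{{\mathcal S}}
\newcommand{\calt}{{\mathcal T}}
\newcommand{\calz}{{\mathcal Z}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
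\newcommand{\Den}{\mathrm{Den}}
\newcommand{\dDen}{\partial\mathrm{Den}}
\newcommand{\Int}{\mathrm{Int}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title{The Kudla-Rapoport formula over a dyadic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

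\begin{abstract}
In this paper, we prove the local Kudla-Rapoport conjecture for the unramified quadratic extension of an arbitrary finite extension of $\QQ_2$.
That is, for every $n$, the arithmetic intersection number of $n$ special divisors on the unitary Rapoport-Zink space of signature $(1,n-1)$ equals the central derivative of the hermitian Siegel series.
In odd residue characteristic this is a theorem of Li and Zhang.
Our argument treats all primes alike. Its main geometric input is a linear equivalence on a Deligne-Lusztig variety, obtained by computing a top Chern class.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}
{\bf Background.}
In 2011, S.~Kudla and M.~Rapoport (cf.~\cite{KR}) attached an arithmetic intersection number $\Int(L)$ to a lattice $L$ in the non-split hermitian space of dimension $n$ over an unramified quadratic extension $E/F$ of $p$-adic fields.
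They conjectured that it equals the central derivative $\dDen(L)$ of the normalized Siegel series of $L$.
This is the local identity behind the arithmetic Siegel-Weil formula for unitary Shimura varieties at an inert place.
Working over $\QQ_p$ with $p$ odd, they proved it when the intersection has dimension zero, and Terstiege \cite{Te} settled the case $n=3$.
C.~Li and W.~Zhang \cite{LZ1} then proved it for all $n$ and all $F$ of odd residue characteristic.
Their theorem is one of the inputs of the arithmetic inner product formula of Li and Liu \cite{LL}.

Both sides of the conjecture make sense for $p=2$. However, the works on which the known proof rests, notably \cite{KR}, \cite{Te}, \cite{Vo} and \cite{VW}, assume that $p$ is odd, and in the global applications in \cite{LZ1} the places above $2$ are required to split.
For orthogonal groups of small rank the prime $2$ has been included, by Gross and Keating \cite{GK} and recently by Chen and Zhu \cite{CZ}.
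As far as we know, the unramified unitary conjecture in arbitrary rank has remained open over dyadic fields.
\\

{\bf Main results.}
We prove the conjecture for every $p$-adic field $F$, the new case being $p=2$ (cf.~Theorem \ref{th.5.1}). Explicitly,
\[
\Int(L)=\dDen(L)=\sum_{L\subset L'\subset L'^\vee}\ \prod_{i=1}^{t(L')-1}\bigl(1-(-q)^i\bigr),
\]
where $q$ is the cardinality of the residue field of $F$ and $t(L')$ is the minimal number of generators of $L'^\vee/L'$.
There is no restriction on $n$, on $L$, or on the ramification of $F$ over $\QQ_2$.
The result is local, and we do not discuss integral models of Shimura varieties at $2$.

The outline of the proof is that of Li and Zhang. One fixes a sublattice $L^\flat$ of rank $n-1$, lets the last vector vary, splits both sides into a horizontal and a vertical part, and argues by induction on the determinant of $L^\flat$ (cf.~\cite{LZ1}).
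As in \cite{LZ2} and \cite{HLSY}, it suffices to know the integrals of the vertical parts along the span of $L^\flat$.

We depart from \cite{LZ1} in the treatment of the vertical part on the geometric side. In that paper it is controlled by the Tate conjecture for certain Deligne-Lusztig varieties, together with Terstiege's calculations for $n=3$.
We use neither. The relation among divisors that is needed follows from the Chern class of a locus of Frobenius fixed points (cf.~Theorem \ref{th.2.1}).
The multiplicities of the special divisors follow from a self-intersection argument (cf.~Proposition \ref{prop.2.1}).
Finally, a formula on the normal cone shows both that $\Int(L)$ is well defined and that its vertical part is a combination of degrees on curves (cf.~Proposition \ref{prop.3.2} and Theorem \ref{th.3.1}).
Those known facts about special cycles which we need are proved again for all $p$, with an indication of their origin.
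\\

{\bf The structure of the paper.}
Section 1 defines the two sides of the conjecture and collects the general theorems on formal modules that we use.
In Section 2, we compute the restriction of a special divisor to a Deligne-Lusztig variety.
In Sections 3 and 4, we study $\Int$ and $\dDen$, respectively, as functions of the last vector.
In Section 5, we treat lattices of rank two and complete the induction.

\bigskip

{\bf Notation.}
Throughout, $p$ is any prime and $F$ is a finite extension of $\QQ_p$, with valuation ring $\frko$, uniformizer $\vpi$ and residue field $\FF_q$.
We write $\breve F$ for the completed maximal unramified extension of $F$, $\bo$ for its valuation ring, $k$ for its residue field, and $\sigma$ for the Frobenius over $F$.
Let $E\subset\breve F$ be the quadratic subextension, with valuation ring $\frko_E$.
The valuation $\ord$ is normalized by $\ord(\vpi)=1$ on all extensions of $F$.
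For a perfect $k$-algebra $R$, the ring of Witt vectors of $R$ relative to $\frko$ is denoted by $W(R)$.

Hermitian forms $(x,y)$ over $E$ are linear in $x$, and we put $\val(x)=\ord((x,x))$.
The $\frko_E$-span of $x_1,\dots,x_r$ is denoted by $\langle x_1,\dots,x_r\rangle$.
A non-degenerate lattice $L$ with dual $L^\vee$ is \emph{integral} if $L\subset L^\vee$. Its \emph{type} $t(L)$ is then the dimension of the radical of $L/\vpi L$.
It is a \emph{vertex lattice} if moreover $\vpi L^\vee\subset L$.
The trace $\frko_E\to\frko$ and the norm $\frko_E^\times\to\frko^\times$ are surjective. Hence, for every $p$, a non-degenerate lattice has an orthogonal basis whose norms are powers of $\vpi$ (cf.~\cite[\S 7]{Ja}).
For $t\ge1$ we put
\[
\mu(t)=\prod_{i=1}^{t-1}\bigl(1-(-q)^i\bigr).
\]

\section{Special cycles and the Siegel series}

Let $S$ be an $\bo$-scheme on which $\vpi$ is locally nilpotent.
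By a \emph{formal module} over $S$ we mean a formal $p$-divisible group $X$ with a strict action of $\frko$.
Heights are taken relative to $\frko$, and $X^\vee$ is the dual in the sense of Faltings \cite{Fal}, which is the usual dual if $F=\QQ_p$.
If $\frko_E$ acts on an $\bo$-module $D$, we write $D=D_0\oplus D_1$, where $\frko_E$ acts on $D_0$ through $\frko_E\subset\bo$ and on $D_1$ through the conjugate embedding.

\begin{definition}\label{def.1.1}
A \emph{hermitian module of signature $(r,s)$} is a formal module $X$ of height $2(r+s)$ with an action of $\frko_E$ extending that of $\frko$, and with a principal polarization $\lambda_X$ whose Rosati involution induces the conjugation on $\frko_E$, such that $(\Lie X)_0$ and $(\Lie X)_1$ have ranks $r$ and $s$.
\end{definition}

Fix a hermitian module $\EE$ of signature $(0,1)$ over $k$, and let $\cale$ be its unique lifting to $\bo$.
Fix also a hermitian module $\XX$ of signature $(1,n-1)$ over $k$ whose underlying formal module is isogenous to $\EE^n$.
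The space $\VV=\VV_n=\Hom_{\frko_E}(\EE,\XX)\otimes\QQ$ carries the hermitian form
\[
(x,y)=y^*\circ x\in\End_{\frko_E}(\EE)\otimes\QQ=E,\qquad y^*=\lambda_\EE^{-1}\circ y^\vee\circ\lambda_\XX .
\]

\begin{definition}\label{def.1.2}
Let $\caln=\caln_n$ be the functor which classifies hermitian modules $X$ of signature $(1,n-1)$ over $S$, together with an $\frko_E$-linear quasi-isogeny $\rho:X\to\XX$ over $S\otimes k$ preserving the polarizations.
For $x\in\VV$, let $\calz(x)\subset\caln$ be the locus where $\rho^{-1}\circ x$ lifts to a homomorphism $\cale\to X$.
For $L=\langle x_1,\dots,x_r\rangle$, put $\calz(L)=\calz(x_1)\cap\dots\cap\calz(x_r)$.
\end{definition}

The following two theorems hold for every $p$.

\begin{theorem}[{\cite[Proposition 2.9, Theorem 2.16, Proposition 2.32]{RZ}}]\label{th.1.1}
The functor $\caln$ is a separated formal scheme, locally formally of finite type over $\bo$, and the irreducible components of $\caln_\red$ are projective over $k$.
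Each $\calz(x)$ is a closed formal subscheme.
\end{theorem}

Indeed, $\caln$ is cut out by closed conditions in the Rapoport-Zink space of the $p$-divisible group underlying $\XX$.

\begin{theorem}[{\cite{Me}, \cite[Annexe B]{Far}, \cite{ACZ}, \cite[\S 3]{KRZ}}]\label{th.1.2}
\leavevmode
\begin{itemize}
\item[(1)] A formal module $X$ over $S$ has a functorial exact sequence of vector bundles
\[
0\to\Fil X\to\DD(X)\to\Lie X\to0,\qquad \Fil X=(\Lie X^\vee)^* .
\]
If $S\subset S'$ is defined by an ideal of square zero, then $\DD(X)$ extends functorially to $S'$.
The liftings of $X$ to $S'$ correspond to the liftings of the subbundle $\Fil X$, and a homomorphism lifts if and only if it respects the lifted subbundles.
\item[(2)] Formal modules over a perfect $k$-algebra $R$ are equivalent to finite projective $W(R)$-modules $M$ with an injective, $\sigma^{-1}$-linear, topologically nilpotent operator $V$ such that $M/VM$ is a projective $R$-module. One has $\Lie X=M/VM$.
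\end{itemize}
Both constructions are compatible with duality. In particular, a principal polarization induces a perfect skew-symmetric pairing.
\end{theorem}

For a hermitian module, the polarization puts $\DD(X)_0$ and $\DD(X)_1$ in perfect duality, and $(\Fil X)_1$ is the annihilator of $(\Fil X)_0$.
So the liftings of a point of $\caln$ along $S\subset S'$ correspond to the liftings of the hyperplane $(\Fil X)_0\subset\DD(X)_0$.
Hence $\caln$ is formally smooth over $\bo$, and its completed local rings at closed points are regular of dimension $n$.
We denote by $\call$ the line bundle $(\Lie X)_0$ on $\caln$.

Fix a generator $\epsilon$ of $\Fil\cale=\DD(\cale)_0$.
Let $K/\breve F$ be finite, and let $X$ be an $\frko_K$-point of $\calz(x)$. Put $v_x=\DD(x)\epsilon\in(\Fil X)_0$.
The liftings of $X$ to the dual numbers over $\frko_K$ correspond to the linear maps $\varphi:(\Fil X)_0\to(\Lie X)_0$, and
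\begin{equation}\label{eq.tangent}
\text{the lifting $\varphi$ lies in $\calz(x)$}\iff\varphi(v_x)=0 .
\end{equation}

\begin{proposition}[cf.~{\cite[Proposition 3.5]{KR}}, \cite{Ho}]\label{prop.1.1}
For $x\neq0$, the locus $\calz(x)$ is an effective Cartier divisor, possibly empty, and
$\calo(\calz(x))|_{\calz(x)}\cong\call|_{\calz(x)}$.
\end{proposition}

\begin{proof}
Let $I$ be the ideal of $\calz(x)$. By Theorem \ref{th.1.2} (1), the map $\DD(x)$ is defined modulo $I^2$, and the image of $\DD(x)\epsilon$ in $\call/I^2\call$ has zero scheme exactly $\calz(x)$.
This gives a surjection $\call^{-1}|_{\calz(x)}\to I/I^2$. By Nakayama's lemma, $I$ is locally principal.
It remains to see that $I$ is non-zero in each completed local ring.

Suppose that it is zero in one of them, and choose an $\bo$-point $X$ of that ring.
Then $x^\vee:X^\vee\to\cale^\vee$ is a non-zero homomorphism of formal groups in characteristic $0$, so it is non-zero on Lie algebras.
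This means that $v_x\ne0$. By \eqref{eq.tangent}, some lifting of $X$ is not in $\calz(x)$, a contradiction.
\end{proof}

For a perfect $k$-algebra $R$, we equip $\VV\otimes_{\frko_E}W(R)$ with
\[
\{x\otimes a,\,y\otimes b\}=(x,y)\,a\,\sigma(b),\qquad \tau=1\otimes\sigma^2 .
\]
For a finite projective $W(R)$-lattice $A$ in it, put $A^\vee=\{v\mid\{v,A\}\subset W(R)\}$.
Since $\{\tau v,v'\}=\sigma\{v',v\}$, we have $A^{\vee\vee}=\tau A$.

\begin{lemma}[cf.~\cite{Vo}, \cite{KR}]\label{lem.1.1}
The set $\caln(R)$ is identified with the set of lattices $A$ such that $A\subset A^\vee$ and $A^\vee/A$ is an invertible $R$-module.
The line bundle $\call$ becomes $A^\vee/A$, and $A$ lies in $\calz(x)$ if and only if $x\in A$.
\end{lemma}

\begin{proof}
The Dieudonn\'e module of $\EE$ has a graded basis $e_0,e_1$ with $Ve_1=e_0$ and $Ve_0=\vpi e_1$.
Let $M$ be the Dieudonn\'e module of a point of $\caln(R)$.
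Since $\XX$ is isogenous to $\EE^n$, the map $x\mapsto xe_0$ identifies $\VV\otimes W(R)$ with $M_0[1/\vpi]$, and $\tau$ with $\vpi V^{-2}$.
If $[\ ,\ ]$ denotes the polarization pairings, then $\{v,v'\}=[v,V^{-1}v']/[e_0,e_1]$.

Put $A=VM_1$. Since the polarization is principal, $M_0=A^\vee$, and so $\call=A^\vee/A$.
An element $x$ is a homomorphism if and only if $xe_0\in M_0$ and $xe_1\in M_1$, that is, if and only if $x\in A$.

Conversely, let $A$ be as in the statement. By duality $A^\vee/\tau A$ is also invertible, so $A/V^2A^\vee$ is projective of rank $n-1$ over $R$.
Thus $M=A^\vee\oplus V^{-1}A$ defines a point of $\caln(R)$.
\end{proof}

For a lattice $A$ over $\bo$, the parity of the index of $A$ in $A^\vee$ does not depend on $A$. As $\caln(k)\ne\emptyset$, the determinant of $\VV$ has odd order.
Hence $\VV$ has no self-dual lattice. It is determined by $n$, and therefore $\caln_n$ does not depend on the choice of $\XX$.
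We also note that $\calz(L)$ is empty unless $(L,L)\subset\frko_E$.

\begin{definition}\label{def.1.3}
Let $L\subset\VV$ be a lattice with basis $x_1,\dots,x_n$. Let $K(x_1,\dots,x_r)$ be the tensor product of the complexes $\calo(-\calz(x_i))\to\calo_\caln$ for $1\le i\le r$. We put
\[
\Int(L)=\chi\bigl(\caln,\calo_{\calz(x_1)}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\calo_{\calz(x_n)}\bigr)=\chi\bigl(K(x_1,\dots,x_n)\bigr),
\]
where $\chi$ is the alternating sum of the $\bo$-lengths of the hypercohomology groups.
\end{definition}

This number is finite and independent of the basis, by Propositions \ref{prop.3.1} and \ref{prop.3.2} below.

Suppose that $e\in\VV_{n+1}$ satisfies $(e,e)=1$. Over $\calz(e)$, the idempotent $ee^*$ splits $X$ as a product $\cale\times X'$ of hermitian modules. We obtain
\begin{equation}\label{eq.cancel}
\calz(e)\cong\caln_n,\qquad e^\perp\cong\VV_n .
\end{equation}
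For $x\in e^\perp$, this identifies $\calz(x)\cap\calz(e)$ with the divisor $\calz(x)$ of $\caln_n$.

We turn to the analytic side. Let $B$ be a Gram matrix of $L$. For $m\ge n$ the local density is
\[
\alpha_m(B)=\lim_{N\to\infty}q^{-Nn(2m-n)}\,\#\{Y\in\mathrm M_{m,n}(\frko_E/\vpi^N)\mid{}^tY\,\overline Y\equiv B \bmod \vpi^N\}.
\]
The \emph{normalized Siegel series} is the polynomial $\Den(X,L)$ whose value at $X=(-q)^{n-m}$ is $\alpha_m(B)/\alpha_m(\mathbf 1_n)$. We put
\[
\dDen(L)=-\frac{d}{dX}\Den(X,L)\Big|_{X=1}.
\]
The next formula is the hermitian form, given in \cite{LZ1}, of a formula of Cho and Yamauchi \cite{CY}.

\begin{proposition}\label{prop.1.2}
For every lattice $L\subset\VV$ of rank $n$ we have
\[
\dDen(L)=\sum_{L\subset L'\subset L'^\vee}\mu(t(L')).
\]
\end{proposition}

\begin{proof}
Put $X=(-q)^{n-m}$, and sort the embeddings of $L$ in the self-dual lattice of rank $m$ by their saturation $L'$.
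Those with a given $L'$ contribute $X^{2\,\mathrm{length}(L'/L)}$ times the density of the primitive embeddings of $L'$.
Since the trace is surjective, the map $Y\mapsto{}^tY\overline Y$ is smooth at primitive matrices. So the primitive density may be computed modulo $\vpi$.

A non-degenerate hermitian space of dimension $j$ over $\FF_{q^2}$ has $q^{2j-1}(1-(-q)^{-j})$ vectors of norm $1$, and $q^{2j-1}(1-(-q)^{-j})(1-(-q)^{1-j})$ non-zero isotropic vectors.
Embedding an orthogonal basis of $L'/\vpi L'$ one vector at a time, we find the primitive density $\prod_{i=0}^{n+t(L')-1}(1-(-q)^{i-m})$. Therefore
\[
\Den(X,L)=\sum_{L\subset L'\subset L'^\vee}X^{2\,\mathrm{length}(L'/L)}\prod_{i=0}^{t(L')-1}(1-(-q)^iX).
\]
Every $L'$ has $t(L')\ge1$, and the assertion follows by differentiation.
\end{proof}

\section{Special divisors on a Deligne-Lusztig variety}

\begin{lemma}[cf.~{\cite[Lemma 2.1]{Vo}}]\label{lem.2.1}
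For $A\in\caln(k)$, the lattice $\Lam=A\cap\VV$ is a vertex lattice.
\end{lemma}

\begin{proof}
Clearly $\Lam$ is integral, and $\breve\Lam=\Lam\otimes\bo$ is the largest $\tau$-stable sublattice of $A$.
If $A=\tau A$, then $\Lam^\vee/\Lam$ has length one and we are done.
Otherwise $A^\vee=A+\tau A$.

Put $A_i=A\cap\tau A\cap\dots\cap\tau^iA$, and let $d\geq 1$ be minimal with $A_d=\breve\Lam$.
For $i<d$, the module $A_i/A_{i+1}$ is non-zero and embeds in $\tau^iA/(\tau^iA\cap\tau^{i+1}A)$, so it has length one.
In particular $A_{d-1}\subset\vpi^{-1}\breve\Lam$.
If $i+1<d$, then $A_{i+1}$ and $\tau A_{i+1}$ are distinct and of colength one in $\tau A_i$, so their sum is $\tau A_i$.
By descending induction $A\subset\vpi^{-1}\breve\Lam$. Hence $\breve\Lam^\vee=\sum_i\tau^iA^\vee\subset\vpi^{-1}\breve\Lam$.
\end{proof}

Let $\Lam\subset\VV$ be a vertex lattice.
The form $\vpi(x,y)$ makes $\Ome=\Lam^\vee/\Lam$ a non-degenerate hermitian space over $\FF_{q^2}$, of odd dimension $2d+1$.
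For any $k$-algebra $R$ we extend it to $\Ome\otimes R$ as a pairing $\{\ ,\ \}$ which is linear in the first variable and $q$-linear in the second. We put $\tau(x\otimes a)=x\otimes a^{q^2}$.
For a subbundle $U$ we put $U^\perp=\{v\mid\{v,U\}=0\}$.

\begin{definition}\label{def.2.1}
Let $Y=Y_\Lam$ be the projective $k$-scheme of subbundles $U\subset\Ome\otimes\calo$ of rank $d$ with $U\subset U^\perp$, and let $\calq$ be the line bundle $U^\perp/U$.
For an isotropic line $\ell\subset\Ome$, let $Y_\ell\subset Y$ be the closed subscheme where $\ell\subset U$.
\end{definition}

These are the Deligne-Lusztig varieties of \cite{Vo} and \cite{VW}. For their study as Fano schemes of hermitian hypersurfaces, see \cite{Ch}.
Since $\{\tau u,u'\}=\{u',u\}^q$, we have $\tau U\subset U^\perp$ on $Y$.

\begin{lemma}\label{lem.2.2}
The scheme $Y$ is smooth of pure dimension $d$, and $\calq^{-1}$ is ample. Each $Y_\ell$ is a smooth divisor with normal bundle $\calq|_{Y_\ell}$.
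\end{lemma}

\begin{proof}
At a point $U$, the differential of the equations $\{U,U\}=0$ is the projection
\[
\Hom(U,\Ome_k/U)\to\Hom(U,\Ome_k/U^\perp).
\]
It is surjective, so $Y$ is smooth with tangent bundle $\Hom(U,\calq)$.
The bundle $(\Ome\otimes\calo)/U^\perp$ is dual to the $q$-Frobenius pull-back of $U$, whence $\calq\cong(\det U)^{q-1}$.
Finally, $Y_\ell$ is the scheme of the same kind attached to $\ell^\perp/\ell$. Its tangent bundle is $\Hom(U/\ell,\calq)$, so its normal bundle is $\Hom(\ell,\calq)$.
\end{proof}

The following relation is the key to our proof.

\begin{theorem}\label{th.2.1}
Suppose that $d\geq1$, and let $y\in\Ome$ be anisotropic. Then
\[
\sum_\ell[Y_\ell]=c_1(\calq)+q^2\sum_{\ell\perp y}[Y_\ell]
\]
in $\mathrm{Pic}(Y)$, where $\ell$ runs over the isotropic lines of $\Ome$.
\end{theorem}

\begin{proof}
Let $\pi:P\to Y$ be the bundle of lines in $U$, let $\cals\subset\pi^*U$ be the tautological line bundle, and put $\xi=-c_1(\cals)$. We omit $\pi^*$ from the notation.
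The variety $P$ is smooth of dimension $2d-1$, and maps to $\PP(\Ome_k)$. The fibre over a rational point $\ell$ is $Y_\ell$ if $\ell$ is isotropic, and is empty otherwise.

The map $\tau$ induces a homomorphism
\[
s:\cals^{\otimes q^2}\to U^\perp/\cals .
\]
Its zero scheme is the inverse image of the fixed scheme of the $q^2$-Frobenius of $\PP(\Ome_k)$, which is the reduced set of rational points.
So the zero scheme is $\coprod_\ell Y_\ell$. Its codimension is $d$, the rank of $U^\perp/\cals$.
By \cite[Proposition 14.1]{Fu},
\begin{equation}\label{eq.chern1}
\sum_\ell[Y_\ell]=\pi_*\,c_d\bigl((U^\perp/\cals)\otimes\cals^{-q^2}\bigr).
\end{equation}

The linear form $\{\cdot,y\}$ is nowhere zero on $U^\perp$, because $y$ lies in no $U$. Its kernel $H$ is a bundle of rank $d$, and $U^\perp/H$ is trivial.
Consider the virtual bundle $G=(H-\cals)\otimes\cals^{-q^2}$.
Let $P'\subset P$ be the zero scheme of $\{\cdot,y\}$ on $\cals$.
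The differential in the proof of Lemma \ref{lem.2.2}, applied to the space $y^\perp$ of dimension $2d$, shows that only finitely many $U$ lie in $y^\perp$. Hence $P'$ is a Cartier divisor, of class $\xi$.
On $P'$, the map $s$ takes values in the subbundle $H/\cals$ of rank $d-1$. Its zero scheme there is $\coprod_{\ell\perp y}Y_\ell$, of codimension $d-1$ in the Cohen-Macaulay scheme $P'$. Therefore
\begin{equation}\label{eq.chern2}
\sum_{\ell\perp y}[Y_\ell]=\pi_*\bigl(\xi\,c_{d-1}(G)\bigr).
\end{equation}

The bundle in \eqref{eq.chern1} has class $G+\cals^{-q^2}$, so its top Chern class is $c_d(G)+q^2\xi\,c_{d-1}(G)$.
For any bundle $H'$ of rank $d$ and any line bundle $\cals'$, one has $c_d(H'-\cals')=c_d(H'\otimes\cals'^{-1})$. Thus
\[
c_d(G)=c_d(H\otimes\cals^{-1})=\xi^d+c_1(H)\xi^{d-1}+\cdots .
\]
Since $\pi_*\xi^{d-1}=1$ and $\pi_*\xi^d=-c_1(U)$, we get $\pi_*c_d(G)=c_1(H)-c_1(U)=c_1(\calq)$.
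Comparing \eqref{eq.chern1} and \eqref{eq.chern2} gives the theorem.
\end{proof}

For a perfect $k$-algebra $R$ and $U\in Y(R)$, the inverse image $A$ of $U$ in $\Lam^\vee\otimes W(R)$ satisfies the conditions of Lemma \ref{lem.1.1}.
So we have a morphism from the perfection of $Y$,
\[
j=j_\Lam:Y^\perf\to\caln_\red,\qquad j^*\call=\calq .
\]
It maps $Y(k)$ bijectively onto $\{A\in\caln(k)\mid\Lam\subset A\}$.
As $\caln_\red$ is locally of finite type, $j$ factors through a finite Frobenius twist of $Y$.
Hence its image is closed, and pull-backs by $j$ may be regarded as $\QQ$-line bundles or $\QQ$-divisors on $Y$.

\begin{example}\label{ex.2.1}
The space $\VV_2$ is anisotropic. Its only vertex lattice is $\{x\mid\val(x)\ge0\}$, for which $d=0$. By Lemma \ref{lem.2.1}, $\caln_2(k)$ is a single point.
\end{example}

\begin{proposition}\label{prop.2.1}
Let $0\ne x\in\VV$. In $\mathrm{Pic}(Y)\otimes\QQ$ we have
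\[
j^*\calo(\calz(x))=
\begin{cases}
\calq&\text{if $x\in\Lam$,}\\
\calo(Y_\ell)&\text{if $x\in\Lam^\vee$ spans an isotropic line $\ell$ of $\Ome$,}\\
\calo&\text{otherwise.}
\end{cases}
\]
\end{proposition}

\begin{proof}
In the first case $j$ factors through $\calz(x)$, and Proposition \ref{prop.1.1} applies. In the third case the image of $j$ does not meet $\calz(x)$.
In the second case $j^*\calz(x)=\sum m_iD_i$ with $m_i\in\QQ$, where the $D_i$ are the connected components of $Y_\ell$. We show that $m_i=1$.

(1) Suppose that $d\ge2$. We restrict $j^*\calo(\calz(x))$ to $D_i$.
The result is $\calq|_{D_i}$ by Proposition \ref{prop.1.1}, and it is $m_i$ times this class by Lemma \ref{lem.2.2}.
As $\dim D_i\ge1$ and $\calq^{-1}$ is ample, $m_i=1$.

(2) Suppose that $d=1$. Write $\VV_{n+2}=\VV\perp(Ee+Ef)$, where $e,f$ are isotropic and $(e,f)=1$.
The lattice $\langle e,f\rangle$ has an orthonormal basis, so $\caln=\calz(\langle e,f\rangle)\subset\caln_{n+2}$ by \eqref{eq.cancel}.
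The vertex lattice $\Lam'=\Lam\perp\langle e,\vpi f\rangle$ gives a surface $Y'=Y_{\Lam'}$.
The locus in $Y'$ where $f\in U$ is $Y$, and $j_{\Lam'}$ restricts to $j$ on it.
By (1) we have $j_{\Lam'}^*\calz(x)=Y'_\ell$, and by definition $Y'_\ell\cap Y=Y_\ell$ as schemes.
\end{proof}

We now express these results in the form used later. Let $n\geq2$, and fix an orthogonal decomposition $\VV=\VV^\flat\perp\VV'$ with $\dim\VV'=1$, and a Haar measure on $\VV^\flat$.
The integers $\val(w)$, for $0\ne w\in\VV'$, form one class modulo $2$.

\begin{definition}\label{def.2.2}
A function $\phi$ on $\VV\smallsetminus\VV^\flat$ is \emph{balanced} if the integral
\[
\int_{\VV^\flat}\phi(u+w)\,du
\]
converges absolutely and has the same value for all non-zero $w\in\VV'$ with $\val(w)\ge-1$.
\end{definition}

\begin{corollary}\label{cor.2.1}
Let $C$ be an irreducible closed curve in the image of $j_\Lam$. Then the function $x\mapsto\deg\calo(\calz(x))|_C$ is balanced.
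\end{corollary}

\begin{proof}
Up to a constant factor, the function is $\phi(x)=\deg j^*\calo(\calz(x))|_{C'}$ for a curve $C'\subset Y$.
Put $\phi(0)=\deg\calq|_{C'}$. By Proposition \ref{prop.2.1}, $\phi$ is supported on $\Lam^\vee$ and invariant under $\Lam$.
Denote the integral by $\Phi(w)$, and let $y$ generate $\Lam^\vee\cap\VV'$. Then $\val(y)\ge-1$.

The function $\Phi$ is invariant under the projection of $\Lam$ to $\VV'$, which is
\[
\langle y\rangle^\vee=\{w\in\VV'\mid\val(w)\ge-\val(y)\}.
\]
If $\val(y)\ge0$, then by parity this lattice contains every $w$ with $\val(w)\geq-1$, and we are done.

Suppose that $\val(y)=-1$. Then $\langle y\rangle$ is an orthogonal summand of $\Lam^\vee$, and $y$ is anisotropic in $\Ome$. The vectors to be considered are $w=cy$ with $c\in\frko_E$.
Up to the factor $\vol(\Lam\cap\VV^\flat)$, the value $\Phi(cy)$ is the sum of $\phi(u+cy)$ over $u\in y^\perp\subset\Ome$. This sum is the degree on $C'$ of
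\[
c_1(\calq)+(q^2-1)\sum_{\ell\perp y}[Y_\ell]\qquad\text{or of}\qquad\sum_{\ell\not\perp y}[Y_\ell],
\]
according as $\vpi$ divides $c$ or not. The two classes agree by Theorem \ref{th.2.1}.
\end{proof}

\section{Induction formula for the intersection number}

In this section and the next, $n\ge2$, the decomposition $\VV=\VV^\flat\perp\VV'$ is fixed, and $L^\flat=\langle x_1,\dots,x_{n-1}\rangle$ is an integral lattice spanning $\VV^\flat$.
Let $\calh\subset\calz(L^\flat)$ be defined by the ideal of $\vpi$-power torsion.

\begin{proposition}[cf.~{\cite[\S\S 2, 4, 5]{LZ1}}]\label{prop.3.1}
\leavevmode
\begin{itemize}
\item[(1)] $\calz(L^\flat)\otimes k$ is a proper $k$-scheme, covered by the images of finitely many $j_\Lam$.
\item[(2)] $\calh$ is reduced, finite and flat over $\bo$.
\item[(3)] If $L$ has rank $n$, then $\calz(L)$ is a proper scheme over $\bo/\vpi^N$ for some $N$.
\end{itemize}
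\end{proposition}

\begin{proof}
(1) Let $\Lam\supset L^\flat$ be a vertex lattice, and let $u+w\in\Lam$ with $u\in\VV^\flat$, $w\in\VV'$.
Then $u\in(L^\flat)^\vee$ and $(u,u)+(w,w)\in\frko$, so $w$ is bounded.
Thus $\Lam$ lies in a fixed lattice $\Lam_0$, and contains $\vpi\Lam_0^\vee$. There are finitely many such $\Lam$.
By Lemma \ref{lem.2.1}, the images of the $j_\Lam$ cover $\calz(L^\flat)_\red$, which is therefore proper.

It remains to show that the ideal $J$ of $\caln_\red$ is nilpotent on $\calz(L^\flat)\otimes k$.
If not, some completed local ring of $\calz(L^\flat)\otimes k$ has a local homomorphism to $k[[T]]$ which does not kill $J$.
It gives a $p$-divisible group $X$ over $k[[T]]$, of which $\EE^{n-1}$ is an isogeny factor by means of $x_1,\dots,x_{n-1}$.
On the geometric generic fibre, the complementary factor has height $2$, dimension $1$ and an action of $E$, so it is isoclinic with the slope of $\EE$.
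Hence $X$ has constant Newton polygon and is isoclinic.
Such a group over $k[[T]]$ is isogenous to a constant one (\cite[Theorem 2.1 and \S3]{OZ}).
By rigidity, $\rho$ then comes from a quasi-isogeny over $\Spec k[[T]]$.
So our point extends to a morphism $\Spec k[[T]]\to\caln$. It factors through $\caln_\red$, a contradiction.

(2) By (1), $\calz(L^\flat)$ is a $\vpi$-adic formal scheme of finite type over $\bo$.
Let $X$ be an $\frko_K$-point of it, with $K/\breve F$ finite.
Since $\DD(x_l^*)v_{x_i}=(x_i,x_l)\epsilon$, the vectors $v_{x_1},\dots,v_{x_{n-1}}$ are linearly independent, and so they span $(\Fil X)_0\otimes K$.
By \eqref{eq.tangent}, every tangent space of the generic fibre of $\calz(L^\flat)$ is zero. So the generic fibre is finite and reduced, and (2) follows.

(3) We may assume that $L$ is integral and contains $L^\flat$. An $\frko_K$-point of $\calz(L)$ would give $n$ independent vectors in $(\Fil X)_0$, which has rank $n-1$.
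So the generic fibre is empty, and we conclude by (1).
\end{proof}

We shall use three facts about a coherent sheaf $\calf$ on a proper scheme $Z$ over $\bo/\vpi^N$, for which we refer to \cite{Kl}.
The function $\chi(\calf\otimes\calm_1^{a_1}\otimes\dots\otimes\calm_r^{a_r})$ is a polynomial in $a_1,\dots,a_r$ of total degree at most $\dim Z$.
It depends only on the numerical classes of the line bundles $\calm_i$ on $Z_\red$.
The group of numerical classes has finite rank.

For odd $p$, the independence of $\Int(L)$ of the basis is due to Terstiege \cite{Te}; see also Howard \cite{Ho}.

\begin{proposition}\label{prop.3.2}
Let $x_1,\dots,x_n$ be a basis of a lattice $L$, and let $\calm$ be a line bundle on $\caln$.
Then $\chi(K(x_1,\dots,x_n)\otimes\calm)$ depends only on $L$, and not on the basis or on $\calm$.
\end{proposition}

\begin{proof}
Put $Z=\calz(L)$ and $K=K(x_1,\dots,x_n)$, let $I$ be the ideal of $Z$, and put $\gr=\bigoplus_l I^l/I^{l+1}$.
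We use the filtration $F^aK_i=I^{a-i}K_i$ of Serre \cite[Chapter IV, A.3]{Se}.
The associated graded complex is locally the Koszul complex of $\gr$ on generators of its irrelevant ideal. As $Z$ is noetherian, it is exact in large degrees.
By the Artin-Rees lemma, $F^aK$ is then exact for large $a$.

By Proposition \ref{prop.1.1}, $K_i|_Z$ is a sum of $\binom ni$ copies of $\call^{-i}$. Hence, for large $a$,
\[
\chi(K\otimes\calm)=\chi\bigl((K/F^{a+1}K)\otimes\calm\bigr)
=\sum_{i=0}^n(-1)^i\binom ni\sum_{l=0}^{a-i}\chi\bigl(I^l/I^{l+1}\otimes\call^{-i}\otimes\calm\bigr).
\]
Let $\overline C=\Proj(\gr[T])$ be the projective completion of the normal cone of $Z$.
It is a proper scheme, and its dimension is at most $n$, because a local ring and its associated graded ring have the same dimension.
For large $a$, the last expression equals
\[
\sum_{i=0}^n(-1)^i\binom ni\chi\bigl(\overline C,\ \calo(a)\otimes\calm\otimes(\calo(1)\otimes\call)^{-i}\bigr).
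\]
This is an $n$-th difference of a polynomial of total degree at most $n$. It is therefore the intersection number $(\calo(1)\otimes\call)^n$ on $\overline C$, which depends only on $Z$.
\end{proof}

Let $z$ be a point of $\caln$ with values in the integers of a finite extension of $\breve F$, taken inside a fixed algebraic closure.
Put $M_z=\{u\in\VV^\flat\mid z\in\calz(u)\}$.
For an integral lattice $M$ spanning $\VV^\flat$ and for $x\notin\VV^\flat$, put
\[
h_M(x)=\sum_{z:\ M_z=M}\ord f_x(z),
\]
where $f_x$ is a local equation of $\calz(x)$. This is finite by Proposition \ref{prop.3.1}.

\begin{lemma}[cf.~{\cite[\S4]{LZ1}}]\label{lem.3.1}
If $t(M)\ge2$, then no $z$ satisfies $M_z=M$.
\end{lemma}

\begin{proof}
Suppose that $M_z=M$, and let $X$ be the hermitian module at $z$.
The $\frko_E$-linear maps from the Tate module of $\cale$ to that of $X$ form a self-dual hermitian lattice $T$ of rank $n$, and $M$ embeds isometrically in $T$.
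If $u\in M\cap\vpi T$, then $u$ kills the generic fibre of $\cale[\vpi]$. By flatness it kills $\cale[\vpi]$, so $u\in\vpi M$.
Thus $M/\vpi M$ is a hyperplane in the non-degenerate space $T/\vpi T$, and its radical has dimension at most one.
\end{proof}

\begin{theorem}\label{th.3.1}
For $x\in\VV\smallsetminus\VV^\flat$ we have
\[
\Int(L^\flat+\langle x\rangle)=\sum_{\substack{L^\flat\subset M\subset M^\vee\\ t(M)\le1}}h_M(x)+g(x),
\]
where $g$ is balanced. If $t(L^\flat)\le1$, then $g=0$.
\end{theorem}

\begin{proof}
Let $\calt_0$ be the kernel of $\calo_{\calz(L^\flat)}\to\calo_\calh$. For $i\ge1$, let $\calt_i$ be the $i$-th homology sheaf of $K(x_1,\dots,x_{n-1})$.
Consider a prime of a completed local ring of $\caln$ which contains $f_{x_1},\dots,f_{x_{n-1}}$ but not $\vpi$.
By Proposition \ref{prop.3.1} (2) it has height $n-1$, so these elements form a regular sequence at it.
Hence every $\calt_i$ is killed by a power of $\vpi$, and is a coherent sheaf on a proper scheme. For $\calm\in\mathrm{Pic}(\caln)$ put
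\[
\theta(\calm)=\sum_{i\ge0}(-1)^i\chi(\calt_i\otimes\calm).
\]

The number $\chi(\calo_\calh\otimes K(x)\otimes\calm)$ is the length of $\calo_\calh/(f_x)$.
As $\calh$ is reduced, finite and flat, this is the sum of $\ord f_x(z)$ over the points $z$ of $\calz(L^\flat)$. By Lemma \ref{lem.3.1}, it is the sum over $M$ in the statement.
Therefore Proposition \ref{prop.3.2} gives
\begin{equation}\label{eq.theta}
g(x)=\theta(\calm)-\theta\bigl(\calm\otimes\calo(-\calz(x))\bigr)\qquad\text{for every $\calm$.}
\end{equation}

Let $\Gamma\subset\mathrm{Pic}(\caln)$ be generated by the $\calo(\calz(x))$ with $x\notin\VV^\flat$.
By \eqref{eq.theta}, the function $\theta-\theta(\calo)$ is a homomorphism on $\Gamma$, with value $g(x)$ on $\calo(\calz(x))$.
It kills the classes which are numerically trivial on $\calz(L^\flat)_\red$.
So it is a finite $\QQ$-linear combination of degrees on irreducible curves in $\calz(L^\flat)_\red$.
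Each such curve lies in the image of some $j_\Lam$, and $g$ is balanced by Corollary \ref{cor.2.1}.

Suppose that $t(L^\flat)\le1$. Then $L^\flat$ has a self-dual summand of rank $n-2$.
By \eqref{eq.cancel} and Example \ref{ex.2.1}, the scheme $\calz(L^\flat)\otimes k$ has a single point.
So $f_{x_1},\dots,f_{x_{n-1}},\vpi$ is a regular sequence there, and all the $\calt_i$ vanish.
\end{proof}

\section{Induction formula for the Siegel series}

For an integral lattice $M$ spanning $\VV^\flat$ and for $x\notin\VV^\flat$, put
\[
d_M(x)=\sum_{\substack{x\in L'\subset L'^\vee\\ L'\cap\VV^\flat=M}}\mu(t(L')).
\]
The following is the analytic counterpart of Theorem \ref{th.3.1}. Its second assertion is a weak form of the Fourier computation of \cite[\S7]{LZ1}; we derive it from a Gauss sum.

\begin{theorem}\label{th.4.1}
For $x\in\VV\smallsetminus\VV^\flat$ we have
\[
\dDen(L^\flat+\langle x\rangle)=\sum_{L^\flat\subset M\subset M^\vee}d_M(x).
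\]
If $t(M)\ge2$, then $d_M$ is balanced.
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{prop.1.2}. Let $t=t(M)\ge2$.
For a lattice $P=\langle e\rangle$ in $\VV'$, let $c(P)$ be the sum of $\mu(t(L'))$ over the integral lattices $L'$ which meet $\VV^\flat$ in $M$ and project onto $P$.
These are the lattices
\[
L'=M+\langle u+e\rangle,\qquad u\in M^\vee/M,\quad (u,u)+(e,e)\in\frko .
\]
In particular $c(P)=0$ if $P$ is large, and
\[
\int_{\VV^\flat}d_M(u+w)\,du=\vol(M)\sum_{P\ni w}c(P).
\]
If $\val(e)\le0$ and $\val(w)\ge-1$, then $w\in P$ by parity. So it suffices to prove that $c(P)=0$ when $\val(e)\ge1$.

A self-dual summand of $M$ splits off from each $L'$. We may therefore assume that $M$ has Gram matrix $\mathrm{diag}(\vpi^{a_1},\dots,\vpi^{a_t})$ with all $a_i\ge1$.
The condition on $u$ is now $\val(u)\ge0$. Reducing the Gram matrix of $L'$ modulo $\vpi$, we see that
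\[
t(L')=
\begin{cases}
t-1&\text{if $u\notin\vpi M^\vee$,}\\
t&\text{if $u\in\vpi M^\vee$ and $\val(u)=0$,}\\
t+1&\text{if $u\in\vpi M^\vee$ and $\val(u)\ge1$.}
\end{cases}
\]
Put $\zeta=(-q)^t$, so that
\[
[M^\vee:\vpi M^\vee]=\zeta^2,\qquad\mu(t)=(1+\zeta/q)\mu(t-1),\qquad\mu(t+1)=(1-\zeta)\mu(t).
\]
Let $r_l$ be the proportion of the $u\in M^\vee$ with $\val(u)\ge-l$.
The three cases occur with proportions $r_0-\zeta^{-2}r_2$, $\zeta^{-2}(r_2-r_1)$ and $\zeta^{-2}r_1$. Hence
\begin{equation}\label{eq.cP}
\frac{\zeta^2\,c(P)}{[M^\vee:M]\,\mu(t-1)}=\zeta^2(r_0-q^{-1}r_1)-\zeta(r_1-q^{-1}r_2).
\end{equation}

Let $\psi$ be an additive character of $F$ with conductor $\frko$.
Since the norm is surjective on units, we have
\[
\int_{\frko_E}\psi(b\,a\bar a)\,da=(-q)^{\min(0,\ord b)},\qquad\vol(\frko_E)=1 .
\]
So the average of $\psi(b(u,u))$ over $u\in M^\vee$ depends only on $l=\ord b$, and equals
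\[
\gamma_l=\prod_{i=1}^t(-q)^{\min(0,\,l-a_i)}.
\]
Now $r_l$ is the average of $\gamma_{\ord b}$ over $b\in\vpi^l\frko$, so $r_l-q^{-1}r_{l+1}=(1-q^{-1})\gamma_l$.
As all $a_i\ge1$, we have $\gamma_1=\zeta\gamma_0$. Thus \eqref{eq.cP} vanishes.
\end{proof}

\section{Explicit formula for the intersection number}

\begin{theorem}\label{th.5.1}
Let $F$ be a finite extension of $\QQ_p$, where $p$ may be $2$, and let $n\ge1$. For every lattice $L\subset\VV_n$ of rank $n$,
\[
\Int(L)=\dDen(L)=\sum_{L\subset L'\subset L'^\vee}\mu(t(L')).
\]
\end{theorem}

Both sides vanish if $L$ is not integral. If $(e,e)=1$, then by \eqref{eq.cancel} and Proposition \ref{prop.1.2},
\begin{equation}\label{eq.stable}
\Int(L\perp\langle e\rangle)=\Int(L),\qquad\dDen(L\perp\langle e\rangle)=\dDen(L).
\end{equation}
In particular the case $n=1$ is contained in the case $n=2$, with which we begin. We follow the method of \cite{KR}.

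Let $G$ be the universal deformation of the formal module underlying $\EE$, over the Lubin-Tate ring $R=\bo[[T]]$.
Put $e_0=1$ and $e_s=q^{s-1}(q+1)$ for $s\ge1$.

\begin{theorem}[{\cite[Proposition 5.3]{Gr}; see also \cite{We}}]\label{th.5.2}
Suppose that at a point $z$ of $\Spf R$ of characteristic $0$, the endomorphism ring of $G$ is isomorphic to $\frko+\vpi^s\frko_E$.
Then $\ord T(z)=1/e_s$ if $s\ge1$, and $\ord T(z)\ge1$ if $s=0$.
\end{theorem}

We say that such a point has \emph{level} $s$.

\begin{lemma}\label{lem.5.1}
There is an isomorphism $\caln_2\cong\Spf R$ with the following property.
If $\val(x)=a\ge0$, then the points of $\calz(x)$ of characteristic $0$ consist of $e_s$ points of level $s$, for each $s$ with $0\le s\le a$ and $s\equiv a\bmod2$.
\end{lemma}

\begin{proof}
We first check that $\lambda_\EE$ lifts to $G$. Let $J\subset R$ define the locus where it lifts.
By Theorem \ref{th.1.2} (1), $J/J^2$ is generated by the self-pairing of a generator of $\Fil G$, and this is killed by $2$.
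So $J=(f)$ with $2f\in(f^2)$. If $f\ne0$, then $f$ divides $2$.
This is impossible, since $\lambda_\EE$ lifts to $\cale$.

The pairing $\mathrm{Tr}_{E/F}(b\bar c)$ on $\frko_E$ is perfect. It makes $\frko_E\otimes_\frko G$ a hermitian module of signature $(1,1)$, whose special fibre we take as $\XX$.
The resulting morphism $\Spf R\to\caln_2$ is bijective on points by Example \ref{ex.2.1}, and on tangent spaces by Theorem \ref{th.1.2} (1). So it is an isomorphism.

The trace identifies $\Hom_{\frko_E}(\cale,\frko_E\otimes G)$ with $\Hom_\frko(\cale,G)$ over any base.
Thus $x\in\VV_2$ becomes a quasi-endomorphism of $\EE$, and $\calz(x)$ is the locus where it lifts to a homomorphism $\cale\to G$.
We claim that its height $\mathrm{ht}(x)$ equals $\val(x)$.
The lattices $\{\mathrm{ht}\ge0\}$ and $\{\val\ge0\}$ agree by Example \ref{ex.2.1}.
If $\val(x)=0$, then $x:\EE\to\XX$ is split injective, so it is non-zero on Lie algebras and $\mathrm{ht}(x)=0$.
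Hence the sublattices $\{\mathrm{ht}\ge1\}$ and $\{\val\ge1\}$, both of colength one, also agree. The claim follows on scaling by powers of $\vpi$.

Over $k$, a one-dimensional formal group has at most one subgroup scheme of each order.
Therefore, by taking the kernel of the lifting of $x$, the points of $\calz(x)$ of characteristic $0$ correspond bijectively to the $\frko$-submodules of order $q^a$ in the module $E/\frko_E$ of torsion points of $\cale$.
For $a=2i+s$, there are $e_s$ submodules isomorphic to $\frko/\vpi^i\oplus\frko/\vpi^{i+s}$.
The corresponding lattices in $E$ have multiplier ring $\frko+\vpi^s\frko_E$.
\end{proof}

\begin{proposition}\label{prop.5.1}
Theorem \ref{th.5.1} holds for $n=2$.
\end{proposition}

\begin{proof}
Let $L=\langle x\rangle\perp\langle y\rangle$ with $a=\val(x)\ge0$ and $b=\val(y)\ge0$. Then $a+b$ is odd.
By Proposition \ref{prop.3.1} and the Weierstrass preparation theorem, $\calz(x)$ has the equation $\prod_z(T-T(z))$, where $z$ runs over its points of characteristic $0$. The same holds for $\calz(y)$.
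So $\Int(L)$ is the order of the resultant of these two polynomials.
If $z$ and $z'$ have levels $s\ne s'$, then $\ord(T(z)-T(z'))=1/e_{\max(s,s')}$ by Theorem \ref{th.5.2}. Hence
\[
\Int(L)=\sum_{s,s'}e_{\min(s,s')},
\]
where $s\in\{a,a-2,\dots\}$ and $s'\in\{b,b-2,\dots\}$ are non-negative.

On the other side, we sort the integral lattices $L'\supset L$ by $L'\cap Ex=\langle x'\rangle$ and $L'\cap Ey=\langle y'\rangle$.
Put $s=\val(x')$ and $s'=\val(y')$, and suppose by symmetry that $s<s'$.
The lattices in question are
\[
\langle x',\,y',\,\vpi^{-i}(x'+cy')\rangle,\qquad 0\le2i\le s,\quad c\in(\frko_E/\vpi^i)^\times .
\]
There are $q^{2r}$ of them with $i\le r$. The type is $1$ if $2i=s$, and $2$ otherwise.
So the sum of $\mu(t(L'))$ is $1$ if $s=0$, it is $(1+q)q^{s-1}$ if $s$ is odd, and it is $(1+q)q^{s-2}+q^s-q^{s-2}$ if $s>0$ is even.
In each case this is $e_s$.
\end{proof}

\begin{corollary}\label{cor.5.1}
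Let $n\ge2$, and let $L^\flat$ be as in Section 3. The function
\[
\delta(x)=\Int(L^\flat+\langle x\rangle)-\dDen(L^\flat+\langle x\rangle)
\]
is balanced, and it is zero if $t(L^\flat)\le1$.
\end{corollary}

\begin{proof}
If $t(L^\flat)\le1$ and $L^\flat+\langle x\rangle$ is integral, then this lattice has a self-dual summand of rank $n-2$.
So $\delta=0$ by \eqref{eq.stable} and Proposition \ref{prop.5.1}.

Let $M$ be an integral lattice of type at most one spanning $\VV^\flat$. Its integral overlattices also have type at most one.
Applying the preceding paragraph and Theorems \ref{th.3.1} and \ref{th.4.1} to $M$, we get
\[
\sum_{M\subset M'\subset M'^\vee}h_{M'}=\sum_{M\subset M'\subset M'^\vee}d_{M'} .
\]
By induction on $[M^\vee:M]$, it follows that $h_M=d_M$.

For arbitrary $L^\flat$, the same two theorems now give
\[
\delta=g-\sum_{\substack{L^\flat\subset M\subset M^\vee\\ t(M)\ge2}}d_M ,
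\]
and every term on the right is balanced.
\end{proof}

{\bf Proof of Theorem \ref{th.5.1}.}
We may assume that $n\ge2$ and that $L$ is integral.
Choose an orthogonal basis $x_1,\dots,x_n$ of $L$ with $(x_i,x_i)=\vpi^{a_i}$ and $a_1\le\dots\le a_n$.
As in \cite{LZ1}, we use induction on $\nu(L)=a_1+\dots+a_{n-1}$. This is the least order of a minor of size $n-1$ in any Gram matrix of $L$.

Take $L^\flat=\langle x_1,\dots,x_{n-1}\rangle$ and $\VV'=Ex_n$, and let $\delta$ be as in Corollary \ref{cor.5.1}. We must show that $\delta(x_n)=0$.
If $a_{n-1}=0$, this is part of the corollary. So let $a_{n-1}\ge1$.

Let $u=\sum_{i<n}u_ix_i\in\VV^\flat$ and $0\ne w\in\VV'$, and suppose that $L_1=L^\flat+\langle u+w\rangle$ is integral.
Up to sign, each $u_i\vpi^{\nu(L)}$ is a minor of size $n-1$ of the Gram matrix of $x_1,\dots,x_{n-1},u+w$.
So $\nu(L_1)<\nu(L)$ if $u\notin L^\flat$.
If $u\in L^\flat$, then $L_1=L^\flat\perp\langle w\rangle$, and $\nu(L_1)<\nu(L)$ if $\val(w)<a_{n-1}$.
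By the induction hypothesis, we conclude that
\[
\delta(u+w)=\mathbf 1_{L^\flat}(u)\,\delta(w)\ \text{ for all $u$ and $w$},\qquad\delta(w)=0\ \text{ if $\val(w)\le0$}.
\]
Since $\delta$ is balanced, the first equality shows that $\delta(w)$ is constant for $\val(w)\ge-1$.
Some $w$ has $\val(w)\in\{-1,0\}$, so the constant is zero. In particular $\delta(x_n)=0$. \qed

\begin{example}
Let $L$ have Gram matrix $\vpi\mathbf 1_3$.
It is a vertex lattice, and $Y_L$ is the Fermat curve of degree $q+1$. On this curve Theorem \ref{th.2.1} gives, on taking degrees,
\[
q^3+1=(1-q^2)+q^2(q+1).
\]
The integral overlattices of $L$ are $L$ itself and $q^3+1$ lattices of type one. Hence
\[
\Int(L)=(1+q)(1-q^2)+q^3+1=(1+q)(2-q).
\]
This is negative for all $q>2$. For $F=\QQ_2$, the three divisors meet along a curve and their intersection number is $0$.
\end{example}

\end{document}
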